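\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sE}{\mathcal E}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sP}{\mathcal P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\CAP}{Cap}
\DeclareMathOperator{\hcap}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{A characterization of Sobolev extension domains\\ by capacity and by the reflected heat kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

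\begin{document}
\maketitle

\begin{abstract}
We characterize $W^{1,p}$-extension domains for every $1<p<\infty$, in every dimension, and with no assumption on the topology or the boundary. A domain has the extension property if and only if the $p$-capacity of every condenser relative to the domain is comparable to its capacity in the whole space. An equivalent condition is that the domain satisfies the measure density condition and an explicit lower bound on capacities. The result holds in all complete doubling metric measure spaces with a Poincar\'e inequality. The proof also shows that the extension property passes from $p$ to all slightly larger exponents. For $p=2$, we deduce that a Euclidean domain is an extension domain if and only if the heat kernels of reflected and free Brownian motion are comparable as quadratic forms.

\medskip
\noindent\textbf{Keywords:} Extension domain, condenser capacity, quasiextremal distance, reflected diffusion, Poincar\'e inequality.

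\noindent\textbf{MSC Classification:} 46E35, 46E36, 31C15, 31E05, 35K08.
\end{abstract}

\section{Introduction}

This work gives a necessary and sufficient condition for every Sobolev function on a domain to be the restriction of a Sobolev function on the ambient space.

Jones \cite{Jon} proved that uniform domains in $\R^n$ have this extension property, and Bj\"orn and Shanmugalingam \cite{BS} obtained a version for metric spaces. Murugan \cite{Mur} proved an extension theorem for uniform domains in Dirichlet spaces. He used it to transfer heat kernel estimates from a diffusion to the corresponding reflected diffusion, generalizing work of Gyrya and Saloff-Coste \cite{GyS}. The heat kernel estimates have since been obtained on inner uniform domains \cite{Ant}, and extension techniques led to the solution of the resistance conjecture \cite{Eri}. Uniformity, however, is far from necessary. Two basic questions remain: \emph{which domains have the extension property, and what exactly does this property say about the reflected diffusion?}

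The first question has been answered for bounded simply connected planar domains: see \cite{VGL,Jon} for $p=2$, \cite{Shv10} for $p>2$, and \cite{KRZ} for $1<p<2$. For general domains, Haj\l asz, Koskela and Tuominen \cite{HKT1,HKT2} showed that extension is equivalent to the measure density condition together with the equality of $W^{1,p}(U)$ and the Haj\l asz space $M^{1,p}(U)$; see also \cite{Shv07}. This replaces the problem by that of deciding when two function spaces on $U$ coincide.

There is a classical necessary condition stated in terms of sets. On an extension domain $U$, the capacity between two compact sets $E,F\subset U$ satisfies
\begin{equation}\label{e:qed}
\CAP_{\R^n}(E,F)\le K\CAP_U(E,F).
\end{equation}
This observation goes back to Gol'dshtein and Vodop'yanov; see \cite{GR}. Its homogeneous version says that the curves joining $E$ to $F$ inside $U$ have at least a fixed fraction of the $p$-modulus of all curves joining them \cite{Hes}. Conditions of this kind define the quasiextremal distance domains of Gehring and Martio \cite{GM} and the capacity extension domains of Koskela \cite{Kos90}. For functions of bounded variation, the analogous condition on perimeters is sufficient for extension, by a theorem of Burago and Maz'ya \cite{BM}. For $p>n$, sufficiency can be deduced from \cite{Kos98,Shv10}. For $p=n$ it can be deduced from the theory of Loewner spaces \cite{HeK,KZ}; see also \cite{GIZ}. To our knowledge it has remained open for $1<p<n$. This range includes the case relevant to reflected Brownian motion in dimensions $n\ge3$.

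We prove the following for every domain $U\subset\R^n$ and every $1<p<\infty$.
\begin{enumerate}[(i)]
\item $U$ is a $W^{1,p}$-extension domain if and only if \eqref{e:qed} holds. Equivalently,
\[
|U\cap B(x,r)|\ge cr^n,\qquad
\CAP_U(E,F)\ge \frac{c}{r^{n+p}}\,\bigl|\{(y,z)\in E\times F:|y-z|<r\}\bigr|
\]
for all $x\in U$, $0<r\le1$ and disjoint compact $E,F\subset U$ (Theorem \ref{t:main}). The capacity criterion also holds for homogeneous Sobolev spaces (Theorem \ref{t:hom}).
\item A $W^{1,p}$-extension domain is a $W^{1,p+\epsilon}$-extension domain for all small $\epsilon>0$ (Theorem \ref{t:open}).
\item $U$ is a $W^{1,2}$-extension domain if and only if its Neumann heat kernel is comparable to the Gaussian kernel in the sense of quadratic forms (Theorem \ref{t:heat}).
\end{enumerate}
Theorems \ref{t:main} and \ref{t:open} are proved in doubling metric measure spaces with a Poincar\'e inequality.

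There are two difficulties. First, the argument of Burago and Maz'ya extends the level sets of a function separately and adds the results. For $p>1$ this fails, because the gradients of the pieces can overlap without bound outside $U$. Second, the known arguments for $p\ge n$ rely on a Poincar\'e or Morrey inequality on balls of $U$. For $p<n$, an extension domain need not satisfy a Poincar\'e inequality on balls. An example is given by two opposite cones with a common vertex, joined away from the vertex (cf.\ \cite{AB}). The curves that account for \eqref{e:qed} may therefore travel far from $E$ and $F$, and may be shared between many locations and scales.

The main new step, Proposition \ref{p:bad}, treats the balls on which a given function violates the Poincar\'e inequality. We show that the oscillation on such a ball persists on $k$ larger scales, and that the complement of $U$ has a hole at each of these scales. We then test the capacity condition with an average of $k$ cutoff functions. This bounds the total contribution of these balls by a constant times $k^{1-p}$ times the quantity being estimated. The remaining balls are handled by averaging Lipschitz truncations. That device is due to Keith and Zhong \cite{KZ}, and it also suggested the averaging of cutoff functions. The use of Korevaar--Schoen type energies in the extension problem is motivated by \cite{Mur}.

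\begin{notation}
$B(x,r)$ is an open ball, and $B_U(x,r)=U\cap B(x,r)$. A ball $B$ comes with a center and a radius $r(B)$. We write $AB$ for the concentric ball of radius $Ar(B)$, and $B_U=B\cap U$. We set $[a]=(a\vee0)\wedge1$ for $a\in\R$. The notation $A\lesssim A'$ means $A\le CA'$, where $C$ depends only on $p$, the constants of the ambient space, and the constants in the condition assumed on $U$. Further dependence is shown by subscripts, as in $C_k$.
\end{notation}

\section{Framework and Main results}

\subsection{Sobolev spaces on metric measure spaces}

Fix $1<p<\infty$. Let $(X,d)$ be a complete geodesic space with more than one point, and let $m$ be a doubling Borel measure that is positive and finite on balls. For open $V\subset X$, let $W^{1,p}(V)$ be the Newton--Sobolev space \cite{BB,HKST}. We denote the minimal $p$-weak upper gradient of $f$ by $g_f$, and set
\[
\sE_V(f)=\int_V(g_f^p+|f|^p)\,dm .
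\]
In $\R^n$ this is the usual Sobolev space, and $g_f=|\nabla f|$. We use the product and chain rules for $g_f$, and the fact that $g_f=g_u$ a.e.\ on $\{f=u\}$.

We assume that $X$ supports a $(1,p)$-Poincar\'e inequality. Every complete doubling space with this inequality is bi-Lipschitz to a geodesic one, so the geodesic assumption is only a normalization. For $p=2$, the framework covers strongly local Dirichlet spaces with two-sided Gaussian heat kernel bounds in a complete intrinsic metric \cite{KoZ}.

We need the following known facts. There exist $1\le q<p$ and $\kappa>1$ such that
\begin{align}
\fint_B|u-u_B|\,dm&\lesssim r(B)\Bigl(\fint_Bg_u^q\,dm\Bigr)^{1/q},\label{e:piq}\\
\Bigl(\fint_B|u-u_B|^{\kappa p}\,dm\Bigr)^{1/\kappa}&\lesssim r(B)^p\fint_Bg_u^p\,dm\label{e:sob}
\end{align}
for all balls $B$ and all $u\in W^{1,p}(B)$, where $u_B$ is the average of $u$ on $B$ \cite{KZ,HaK}. In $\R^n$ one can take $q=1$. Spheres have measure zero \cite{Buc}. Locally Lipschitz functions are dense in $W^{1,p}(V)$ for every open $V$ \cite[Chapter 5]{BB}.

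For $r>0$, define a measure on $X\times X$ by
\[
J_r(dx,dy)=\frac{\one_{\{d(x,y)<r\}}}{m(B(x,r))}\,m(dx)\,m(dy).
\]
By doubling, $J_r(E\times F)\asymp J_r(F\times E)$. Applying \eqref{e:sob} to the balls of radius $2r$ centered on an $r$-net gives
\begin{equation}\label{e:ks}
\iint_{X\times X}|u(x)-u(y)|^p\,dJ_r\lesssim r^p\int_Xg_u^p\,dm,\qquad u\in W^{1,p}_{\rm loc}(X),\ r>0 .
\end{equation}

\subsection{Extension domains and condensers}

Throughout, $U\subset X$ is a domain, that is, a non-empty connected open set.

\begin{definition}
$U$ is a \emph{$W^{1,p}$-extension domain} if every $f\in W^{1,p}(U)$ agrees a.e.\ on $U$ with some $u\in W^{1,p}(X)$. By the open mapping theorem, one can then arrange that $\sE_X(u)\le K\sE_U(f)$, with $K$ independent of $f$.

$U$ satisfies the \emph{measure density condition} if there is $c>0$ such that
\begin{equation}\tag{MD}\label{MD}
m(B_U(x,r))\ge c\,m(B(x,r))\qquad\text{for all }x\in U,\ 0<r\le1 .
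\end{equation}
\end{definition}

\begin{definition}
A \emph{condenser} in an open set $V$ is a pair $(E,F)$ of disjoint compact subsets of $V$. A continuous function $f\in W^{1,p}_{\rm loc}(V)$ is \emph{admissible} if $f=0$ on $E$ and $f=1$ on $F$. Taking infima over admissible functions, we set
\[
\CAP_V(E,F)=\inf\sE_V(f),\qquad \hcap_V(E,F)=\inf\int_Vg_f^p\,dm .
\]
\end{definition}

A function $h\ge0$ is a \emph{Haj\l asz gradient} of $f$ on $U$ if
\[
|f(x)-f(y)|\le d(x,y)\bigl(h(x)+h(y)\bigr)
\]
for all $x,y\in U$ outside a null set. The space $M^{1,p}(U)$ consists of those $f\in L^p(U)$ that have a Haj\l asz gradient in $L^p(U)$. Its norm is $\|f\|_p+\inf_h\|h\|_p$. We use the following known extension theorem.

\begin{theorem}[\cite{HKT2,Shv07}]\label{t:hkt}
If $U$ satisfies \eqref{MD} and $1<p_1<\infty$, then there is a bounded linear extension operator $M^{1,p_1}(U)\to M^{1,p_1}(X)\subset W^{1,p_1}(X)$. Its norm is bounded in terms of $p_1$, the doubling constant, and the constant in \eqref{MD}.
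\end{theorem}

It makes no difference whether this is stated for $U$ or for $\overline U$, since \eqref{MD} and the Lebesgue density theorem imply that $m(\partial U)=0$.

\subsection{Main results}

\begin{theorem}[Characterization of extension domains]\label{t:main}
For any domain $U\subset X$, the following are equivalent.
\begin{enumerate}[(a)]
\item $U$ is a $W^{1,p}$-extension domain.
\item There is $K$ such that $\CAP_X(E,F)\le K\CAP_U(E,F)$ for every condenser $(E,F)$ in $U$.
\item $U$ satisfies \eqref{MD}, and there is $K$ such that for every condenser $(E,F)$ in $U$ and all $0<r\le1$,
\[
J_r(E\times F)\le Kr^p\CAP_U(E,F).
\]
\item $U$ satisfies \eqref{MD}, and there is $K$ such that for all $f\in W^{1,p}(U)$ and $0<r\le1$,
\[
\iint_{U\times U}|f(x)-f(y)|^p\,dJ_r\le Kr^p\sE_U(f).
\]
\end{enumerate}
In this case there is a bounded linear extension operator $W^{1,p}(U)\to W^{1,p}(X)$. If $\diam(U)>2$, its norm and the constants in (a)--(d) are bounded in terms of $p$, the constants of $X$, and the constants in any one of (a)--(d).
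\end{theorem}

\begin{theorem}[Self-improvement]\label{t:open}
If $U\subset X$ is a $W^{1,p}$-extension domain, then there is $\epsilon_0>0$ such that $U$ is a $W^{1,p_1}$-extension domain for every $p_1\in[p,p+\epsilon_0]$.
\end{theorem}

In $\R^n$ this was known for $p\ge n$ \cite{Kos98} and for bounded simply connected planar domains \cite{KRZ}. The corresponding statement for smaller exponents is false when $1<p\le n$, as the removable sets of \cite{Kos99} show.

The next two results concern $X=\R^n$, $n\ge2$. Let $L^{1,p}(V)$ be the space of locally integrable functions on $V$ whose gradient belongs to $L^p(V)$.

\begin{theorem}[Homogeneous spaces]\label{t:hom}
For any domain $U\subset\R^n$, the following are equivalent.
\begin{enumerate}[(a)]
\item There is $C$ such that every $f\in L^{1,p}(U)$ has an extension $u\in L^{1,p}(\R^n)$ with $\|\nabla u\|_{L^p(\R^n)}\le C\|\nabla f\|_{L^p(U)}$.
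\item There is $K$ such that $\hcap_{\R^n}(E,F)\le K\hcap_U(E,F)$ for every condenser $(E,F)$ in $U$.
\end{enumerate}
\end{theorem}

Let $p_t$ be the heat kernel of Brownian motion on $\R^n$. Let $p^U_t$ be the heat kernel of reflected Brownian motion, that is, of the Dirichlet form $\frac12\int_U|\nabla f|^2$ with domain $W^{1,2}(U)$. For $f\in L^2(U)$, set
\[
D_t(f)=\frac12\iint_{U\times U}(f(x)-f(y))^2p_t(x,y)\,dx\,dy,
\]
and define $D_t^U(f)$ by the same formula with $p_t^U$ in place of $p_t$.

\begin{theorem}[Heat kernel of reflected Brownian motion]\label{t:heat}
A domain $U\subset\R^n$ is a $W^{1,2}$-extension domain if and only if there is $C$ such that, for all $f\in L^2(U)$ and $0<t\le1$,
\begin{equation}\label{e:heat}
C^{-1}\bigl(D_t(f)+t\|f\|_2^2\bigr)\le D_t^U(f)+t\|f\|_2^2\le C\bigl(D_t(f)+t\|f\|_2^2\bigr).
\end{equation}
\end{theorem}

\subsection{Outline of the work}

Most of the work lies in the implication (c)$\Rightarrow$(a) of Theorem \ref{t:main}. In \S\ref{s:cap} we derive (c) from (b) and study functions with small energy on a ball. In \S\ref{s:osc} we introduce a sharp maximal function and prove the key estimate, Proposition \ref{p:bad}. In \S\ref{s:ext} we apply this estimate twice. The first application approximates Sobolev functions by functions in $M^{1,p}(U)$, and the second bounds their $M^{1,p}$ norms. Theorem \ref{t:heat} is proved in \S\ref{s:heat}.

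Multiplying $d$ by a constant greater than one preserves each of the conditions (a)--(d). Moreover, (a) and \eqref{MD} for the new metric imply the same properties for the old one. \emph{We therefore assume in \S\S\ref{s:cap}--\ref{ss:sum} that $\diam(U)>2$.}

\section{Consequences of the capacity condition}\label{s:cap}

\subsection{Measure density}

The proof of \eqref{MD} below is a variant of the halving argument in \cite{HKT1,HKT2}.

\begin{lemma}\label{l:md}
Suppose that $\hcap_X(E,F)\le K\CAP_U(E,F)$ for every condenser in $U$. Then condition (c) of Theorem \ref{t:main} holds.
\end{lemma}

\begin{proof}
By \eqref{e:ks} we have $J_r(E\times F)\lesssim r^p\hcap_X(E,F)$, so only \eqref{MD} requires proof.

Let $B=B(x,r)$ with $x\in U$ and $r\le1$. Since $U$ is connected and $\diam(U)>2$, there is $y\in U$ with $d(x,y)=r/2$. Label the points $x,y$ as $z,z'$ so that $m(B_U(z,r/4))\le m(B_U(z',r/4))$. The function $V(\rho)=m(B_U(z,\rho))$ is positive and continuous, and tends to $0$ as $\rho\downarrow0$. Hence there are radii $r/4=r_0>r_1>\cdots\downarrow0$ with $V(r_j)=2^{-j}V(r_0)$.

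Fix $j\ge0$. Choose compact sets $E\subset B_U(z',r/4)$ and $F\subset B_U(z,r_{j+1})$, each of measure at least $V(r_j)/4$. The function $[(r_j-d(z,\cdot))/(r_j-r_{j+1})]$ shows that
\[
\CAP_U(E,F)\le2(r_j-r_{j+1})^{-p}V(r_j).
\]
If $u$ is admissible for $(E,F)$ in $X$, then $|u-u_B|\ge1/2$ on $E$ or on $F$. With $\theta_j=V(r_j)/m(B)$, it follows from \eqref{e:sob} that
\[
\theta_j^{1/\kappa}\lesssim\frac{r^p\hcap_X(E,F)}{m(B)}\lesssim\frac{r^p\,\theta_j}{(r_j-r_{j+1})^p}.
\]
Thus $r_j-r_{j+1}\lesssim r(2^{-j}\theta_0)^{(1-1/\kappa)/p}$. Summing over $j$ gives $\theta_0\gtrsim1$. Since $B(z,r_0)\subset B$, this proves \eqref{MD}.
\end{proof}

\emph{From here to the end of \S\ref{ss:sum}, we assume condition (c) of Theorem \ref{t:main}.} Let $\sW$ be the space of functions on $U$ that belong to $W^{1,p}(B_U)$ for every ball $B$. It contains $W^{1,p}(U)$ and all Lipschitz functions.

\subsection{A weak-type estimate for jumps}

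\begin{lemma}\label{l:jump}
Let $0<r\le1$. For all $w\in W^{1,p}(U)$,
\begin{equation}\label{e:01}
J_r(\{w=0\}\times\{w=1\})\lesssim r^p\sE_U(w).
\end{equation}
If $v\in\sW$, $t>0$, and $\phi:X\to[0,1]$ is Lipschitz with bounded support, then
\begin{multline}\label{e:jump}
J_r\bigl(\{(x,y)\in U\times U:\phi(x)=\phi(y)=1,\ |v(x)-v(y)|\ge t\}\bigr)\\
\lesssim r^p\Bigl(t^{-p}\int_{U\cap\{\phi>0\}}g_v^p\,dm+\sE_X(\phi)\Bigr).
\end{multline}
\end{lemma}

\begin{proof}
If $w$ is continuous, then \eqref{e:01} follows from (c) by exhausting the two sets by compact sets. In general, choose continuous $w_i$ converging to $w$ in $W^{1,p}(U)$ and a.e. Apply the continuous case to $[3w_i-1]$ and use Fatou's lemma.

To prove \eqref{e:jump}, assign to the points of $(t/3)\Z$ independent random values, uniform on $\{0,1\}$. Let $\theta:\R\to[0,1]$ be their piecewise linear interpolation. It is $(3/t)$-Lipschitz. If $|a-b|\ge t$, then the event $\{\theta(a)=0,\ \theta(b)=1\}$ has probability at least $1/16$. For $w=\phi\cdot(\theta\circ v)$ we have $0\le w\le\phi$ and $g_w\le3t^{-1}\phi g_v+g_\phi$. Apply \eqref{e:01} to $w$ and take expectations.
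\end{proof}

\subsection{Functions of small energy}

A function with small energy on a ball need not be close to a constant there. The next two lemmas describe what happens instead. The first, proved by De Giorgi iteration, shows that a level reached on a small set is nearly reached on a set of definite size. It is essential that $c_0$ does not depend on $\sigma$.

\begin{lemma}\label{l:persist}
There is $c_0>0$ with the following property. Let $B=B(x,\rho)$ with $x\in U$ and $\rho\le1$. Let $v\in\sW$, $b\in\R$ and $t,\sigma>0$ satisfy
\[
m\bigl(\tfrac12B\cap U\cap\{v\ge b\}\bigr)\ge\sigma m(B),\qquad
\int_{B_U}g_v^p\,dm\le\sigma t^p\rho^{-p}m(B).
\]
Then $m(B_U\cap\{v>b-t\})>c_0m(B)$.
\end{lemma}

\begin{proof}
We may assume $t=1$. For $j\ge0$, put
\[
b_j=b-2^{-j},\quad \rho_j=\tfrac12(1+2^{-j})\rho,\quad
A_j=B_U(x,\rho_j)\cap\{v>b_j\},\quad y_j=\frac{m(A_j)}{m(B)}.
\]
Then $y_0\ge y_1\ge\cdots\ge\sigma$. Suppose that $y_0\le c_0$. The function
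\[
w_j=\Bigl[\frac{\rho_j-d(x,\cdot)}{\rho_j-\rho_{j+1}}\Bigr]\Bigl[\frac{v-b_j}{b_{j+1}-b_j}\Bigr]
\]
equals $1$ on $A_{j+1}$ and vanishes on $U\setminus A_j$. It satisfies
\[
\sE_U(w_j)\lesssim2^{jp}\rho^{-p}(\sigma+y_j)m(B)\lesssim2^{jp}\rho^{-p}y_jm(B).
\]

By doubling and \eqref{MD}, there is $Q>0$ such that $m(B_U(z,r))\gtrsim(r/\rho)^Qm(B)$ for all $z\in B_U$ and $r\le\rho$. Take $r=C_1y_j^{1/Q}\rho$. If $C_1$ is large and $c_0\le C_1^{-Q}$, then $r\le\rho$ and $m(B_U(z,r))\ge2m(A_j)$ for all $z\in B_U$. Hence $m(B_U(z,r)\setminus A_j)\gtrsim m(B(z,r))$ for such $z$. By \eqref{e:01},
\[
m(A_{j+1})\lesssim J_r\bigl((U\setminus A_j)\times A_{j+1}\bigr)\lesssim r^p\sE_U(w_j).
\]
That is, $y_{j+1}\le C2^{jp}y_j^{1+p/Q}$. If also $Cc_0^{p/Q}\le2^{-Q}$, induction gives $y_j\le2^{-jQ}c_0$ for all $j$. This contradicts $y_j\ge\sigma$.
\end{proof}

The second lemma shows that two large sets can be separated with small energy only if the complement of $U$ has a hole nearby.

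\begin{lemma}\label{l:hole}
There are $c_1,\eta_1\in(0,1/8)$ with the following property. Let $B=B(x,\rho)$ with $x\in U$ and $\rho\le1$. Let $v\in\sW$, $a\in\R$ and $t>0$. Suppose that $B_U\cap\{v\le a\}$ and $B_U\cap\{v\ge a+t\}$ both have measure at least $c_0m(B)$, and that
\[
\int_{3B\cap U}g_v^p\,dm\le\eta_1t^p\rho^{-p}m(B).
\]
Then there is $z\in B$ with $\dist(z,U)\ge c_1\rho$.
\end{lemma}

\begin{proof}
Replacing $v$ by $[(v-a)/t]$, we may assume that $a=0$, $t=1$ and $0\le v\le1$. Let $q<p$ be as in \eqref{e:piq}. For a small $c_1$ to be chosen, set $r=c_1\rho$, $\tau=c_1^{p/q}$ and $\eta_1=\tau^p$. Apply \eqref{e:jump} at scale $8r$, with threshold $\tau$ and $\phi=[3-d(x,\cdot)/\rho]$. This gives
\begin{equation}\label{e:I}
I:=\iint_{(2B\cap U)^2}|v(y)-v(y')|^q\,dJ_{8r}
\lesssim\bigl(\tau^q+c_1^p(\eta_1\tau^{-p}+1)\bigr)m(B)\lesssim c_1^p\,m(B).
\end{equation}

Suppose that $\dist(z,U)<r$ for all $z\in B$. Let $\{z_i\}$ be a maximal $r$-separated subset of $B$. Let $\{\psi_i\}$ be a partition of unity on $B$ such that $\psi_i$ is $(C/r)$-Lipschitz and vanishes outside $B(z_i,2r)$. By our supposition and \eqref{MD}, the sets $D_i=B_U(z_i,2r)\subset2B$ satisfy $m(D_i)\asymp m(B(z_i,r))$. Let $v_i$ be the average of $v$ on $D_i$, and define the Lipschitz function $w=\sum_iv_i\psi_i$ on $B$.

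If $d(z_i,z_j)\le4r$, Jensen's inequality gives
\[
|v_i-v_j|^qm(D_i)\le\int_{D_i}|v-v_j|^q\,dm\lesssim\iint_{D_i\times D_j}|v(y)-v(y')|^q\,dJ_{8r}.
\]
The balls $B(z_i,2r)$ have bounded overlap. Summing over $i$ and $j$, we obtain
\[
\int_Bg_w^q\,dm\lesssim r^{-q}I,\qquad\int_{B_U}|v-w|^q\,dm\lesssim I .
\]
Now \eqref{e:piq} and \eqref{e:I} yield
\[
c_0m(B)\le\int_{B_U}|v-w_B|\,dm\le\int_{B_U}|v-w|\,dm+\int_B|w-w_B|\,dm\lesssim c_1^{p/q-1}m(B).
\]
Since $p>q$, this is impossible when $c_1$ is small enough.
\end{proof}

\section{Oscillation on balls}\label{s:osc}

\subsection{A sharp maximal function}

Call $r$ \emph{dyadic} if $r\in\{1,\frac12,\frac14,\dots\}$. For each dyadic $r$, fix a maximal $(r/8)$-separated subset of $U$, and let $\sB_r$ be the family of balls of radius $r$ centered at its points. Let $\sB=\bigcup_r\sB_r$. For each $A\ge1$, the balls $\{AB:B\in\sB_r\}$ have overlap at most $C_A$. Every set of diameter at most $r/4$ that meets $U$ is contained in $\frac12B$ for some $B\in\sB_r$.

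Following John and Str\"omberg (see \cite{Str}), we measure oscillation by quantiles. This is convenient because we shall modify functions on small sets. By doubling and \eqref{MD}, we can fix $s\in(0,c_0/2]$ such that
\begin{equation}\label{e:s}
m(B_U(x,r/4))>4s\,m(B(x,2r))\qquad\text{for all }x\in U,\ 0<r\le1 .
\end{equation}
For $f\in L^p(U)$ and $B\in\sB$, set
\begin{align*}
f_B^-&=\sup\{a:m(B_U\cap\{f<a\})\le sm(B)\},\\
f_B^+&=\inf\{b:m(B_U\cap\{f>b\})\le sm(B)\}.
\end{align*}
Outside a subset of $B_U$ of measure at most $2sm(B)$, the values of $f$ on $B_U$ lie in the interval $I_B=[f_B^-,f_B^+]$. In particular, $I_B$ is non-empty. Also,
\begin{equation}\label{e:quant}
m(B_U\cap\{f\le f_B^-\})\ge sm(B),\qquad m(B_U\cap\{f\ge f_B^+\})\ge sm(B).
\end{equation}
Consequently, for every $p_1\ge1$,
\begin{equation}\label{e:cheb}
s\,|f_B^\pm|^{p_1}m(B)\le\int_{B_U}|f|^{p_1}\,dm .
\end{equation}
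Define the oscillation, the slope, and the sharp maximal function of $f$ by
\[
\omega(B)=f_B^+-f_B^-,\qquad\gamma(B)=\frac{\omega(B)}{r(B)},\qquad
f^\#(x)=\sup_{B\in\sB}\gamma(B)\one_{2B}(x),\quad x\in X .
\]
Note that $f^\#$ is defined on all of $X$. Finally, let $\sP_r$ be the family of those $B\in\sB_r$ that contain a point $z_B$ with $\dist(z_B,U)\ge c_1r$, and let $\sP=\bigcup_r\sP_r$.

\begin{lemma}\label{l:sharp}
Let $f\in L^p(U)$.
\begin{enumerate}[(a)]
\item If $B\in\sB_r$, $B'\in\sB_r\cup\sB_{r/2}$ and $U\cap\frac12B\cap\frac12B'\ne\emptyset$, then $I_B\cap I_{B'}\ne\emptyset$.
\item For a.e.\ $x\in U$, we have $f_B^\pm\to f(x)$ as $r(B)\to0$ with $x\in B$.
\item The function $16f^\#+4|f|$ is a Haj\l asz gradient of $f$ on $U$.
\item If $f\in M^{1,p}(U)$, then $f^\#\in L^p(X)$.
\item For every non-decreasing $\Theta:[0,\infty]\to[0,\infty]$,
\[
\sum_{B\in\sP}\Theta(\gamma(B))\,m(B)\lesssim\int_X\Theta(f^\#)\,dm .
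\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x\in U\cap\frac12B\cap\frac12B'$. Then $B(x,r/4)\subset B\cap B'$ and $B\cup B'\subset B(x,2r)$. By \eqref{e:s}, there is a point of $B_U(x,r/4)$ at which the value of $f$ lies in both intervals.

(b) This holds at every Lebesgue point of $f$, by \eqref{e:quant} and doubling.

(c) Let $x,y$ be distinct points as in (b). If $d(x,y)>1/4$, the term $4|f|$ suffices. Otherwise, choose a dyadic $r$ with $4d(x,y)\le r<8d(x,y)$, and $B\in\sB_r$ with $x,y\in\frac12B$. For $i\ge1$, choose $B_i\in\sB_{2^{-i}r}$ with $x\in\frac12B_i$. By (a) and (b),
\[
\dist(f(x),I_B)\le\sum_{i\ge1}\omega(B_i)\le rf^\#(x).
\]
The same bound holds for $y$, and $\omega(B)\le rf^\#(x)$. Hence $|f(x)-f(y)|\le2r(f^\#(x)+f^\#(y))$.

(d) Let $h\in L^p(U)$ be a Haj\l asz gradient of $f$, extended by zero. Averaging its defining inequality over the two sets in \eqref{e:quant} gives $\gamma(B)\lesssim\fint_Bh\,dm$. The claim follows from the Hardy--Littlewood maximal theorem.

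(e) For $B\in\sP$, let $H_B=B(z_B,c_1r(B)/2)\subset2B$. Then $m(H_B)\asymp m(B)$, and $f^\#\ge\gamma(B)$ on $H_B$. On $H_B$ we have $c_1r(B)/2\le\dist(\cdot,U)\le2r(B)$. Therefore the balls $\{H_B:B\in\sP\}$, taken over all scales together, have bounded overlap.
\end{proof}

\subsection{Balls on which the Poincar\'e inequality fails}

The next proposition concerns balls on which $f$ oscillates, although it agrees outside a small set with a function of small energy. Their total capacity is controlled, with a small constant, by that of larger balls which contain holes.

\begin{proposition}\label{p:bad}
There is a constant $C$ such that for every integer $k\ge1$ there exist $T=T_k\ge4\cdot8^k$ and $\eta=\eta_k>0$ with the following property. Let $f\in L^p(U)$, $v\in\sW$ and $t>0$, and let $r\le1/T$ be dyadic. Suppose that every ball $B$ in a family $\sC\subset\sB_r$ satisfies
\begin{equation}\label{e:bad}
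\omega(B)\ge t,\qquad m(TB\cap U\cap\{v\ne f\})\le\eta m(B),\qquad
\int_{TB\cap U}g_v^p\,dm\le\eta\,\frac{t^p}{r^p}\,m(B),
\end{equation}
where $\omega$ is the oscillation of $f$. Then
\begin{equation}\label{e:key}
\sum_{B\in\sC}\frac{m(B)}{r^p}\le\frac{C}{k^p}\sum_{j=1}^k\ \sum_{\substack{B'\in\sP_{8^jr}\\ \omega(B')\ge t/3}}\frac{m(B')}{r(B')^p}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\sC$ is finite and non-empty. Let $S$ denote the left side of \eqref{e:key}, and put $\rho_j=8^jr$. For $B\in\sC$ and $1\le j\le k$, choose $B^j\in\sB_{\rho_j}$ with $B\subset\frac12B^j$. Then $3B^j\subset TB$ and $m(B)\le m(B^j)\le C_km(B)$.

\smallskip
\noindent\textbf{Step 1}: We show that if $\eta$ is small, depending on $k$, then
\begin{equation}\label{e:anc}
B^j\in\sP_{\rho_j}\quad\text{and}\quad\omega(B^j)\ge t/3 .
\end{equation}
Take $\eta\le s/2$. By \eqref{e:quant} and \eqref{e:bad},
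\begin{equation}\label{e:vq}
m(B_U\cap\{v\le f_B^-\})\ge\tfrac s2m(B),\qquad m(B_U\cap\{v\ge f_B^+\})\ge\tfrac s2m(B).
\end{equation}
Both sets lie in $\frac12B^j$ and have measure at least $\sigma m(B^j)$, where $\sigma=s/(2C_k)$. Moreover,
\[
\int_{3B^j\cap U}g_v^p\,dm\le(3\cdot8^k)^p\eta\,(t/3)^p\rho_j^{-p}m(B^j).
\]
We require $(3\cdot8^k)^p\eta\le\sigma\wedge\eta_1$, where $\eta_1$ is the constant of Lemma \ref{l:hole}. Apply Lemma \ref{l:persist} on $B^j$ to $-v$ and to $v$, with $t/3$ in place of $t$. It shows that
\[
B^j_U\cap\{v<f_B^-+t/3\}\quad\text{and}\quad B^j_U\cap\{v>f_B^+-t/3\}
\]
both have measure greater than $c_0m(B^j)$. The second level exceeds the first by at least $t/3$, so Lemma \ref{l:hole} gives $B^j\in\sP_{\rho_j}$.

Since $c_0\ge2s$ and $\eta\le s/2$, the two sets still have measure greater than $sm(B^j)$ when $v$ is replaced by $f$. Therefore $f^-_{B^j}\le f_B^-+t/3$ and $f^+_{B^j}\ge f_B^+-t/3$. This proves \eqref{e:anc}.

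\smallskip
\noindent\textbf{Step 2}: Let $Z=\bigcup_{B\in\sC}B$, and define
\[
\phi_j=\Bigl[2-\frac{2\dist(\cdot,Z)}{\rho_j}\Bigr],\qquad\phi=\frac1k\sum_{j=1}^k\phi_j .
\]
Then $\phi=1$ on $Z$, and $\{\phi_j>0\}\subset\bigcup_{B\in\sC}2B^j$. The function $g_{\phi_j}$ is at most $2/\rho_j$ and vanishes a.e.\ outside $\{\rho_j/2<\dist(\cdot,Z)<\rho_j\}$. These $k$ sets are pairwise disjoint. Hence
\[
\int_Xg_\phi^p\,dm\le\frac{2^p}{k^p}\sum_{j=1}^k\rho_j^{-p}\,m\Bigl(\bigcup_{B\in\sC}2B^j\Bigr)\lesssim k^{-p}S',
\]
where $S'$ is the double sum on the right side of \eqref{e:key}. Here we used \eqref{e:anc}, counting each distinct ball $B^j$ once. We also have $\int_X\phi^p\,dm\le C_kr^pS$.

By \eqref{e:vq}, for each $B\in\sC$ the pairs $(x,y)\in B_U\times B_U$ with $|v(x)-v(y)|\ge t$ have $J_{2r}$-measure at least a constant times $m(B)$. The balls in $\sC$ have bounded overlap. Thus \eqref{e:jump} at scale $2r$ and \eqref{e:bad} give
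\[
S\lesssim t^{-p}\sum_{B\in\sC}\int_{TB\cap U}g_v^p\,dm+\sE_X(\phi)\lesssim(\eta+C_kT^{-p})S+k^{-p}S'.
\]
The implicit constants do not depend on $k$, $T$ or $\eta$, and $C_k$ does not depend on $T$ or $\eta$. For small $\eta$ and large $T$, the first term on the right is absorbed into the left side.
\end{proof}

\section{The extension property}\label{s:ext}

\subsection{Estimates at a single scale and approximation}\label{ss:single}

\begin{lemma}\label{l:single}
For all $f\in W^{1,p}(U)$ and all dyadic $r$,
\[
A(r):=\sum_{B\in\sB_r}\gamma(B)^pm(B)\lesssim\sE_U(f).
\]
\end{lemma}

\begin{proof}
Let $k$, $T$, $\eta$ be as in Proposition \ref{p:bad}. For $r>1/T$, \eqref{e:cheb} gives $A(r)\le C_k\sE_U(f)$.

Let $r\le1/T$. Group the balls $B\in\sB_r$ with $\omega(B)>0$ according to the number $t\in2^\Z$ for which $t\le\omega(B)<2t$. Take $v=f$. If the last condition in \eqref{e:bad} fails for $B$, then
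\[
\gamma(B)^pm(B)\le2^p\eta^{-1}\int_{TB\cap U}g_f^p\,dm .
\]
By bounded overlap, all such balls together contribute at most $C_k\sE_U(f)$ to $A(r)$. Apply \eqref{e:key} to the other balls in each group, multiply by $(2t)^p$, and sum over $t$. The sum of $t^p$ over $t\in2^\Z$ with $t\le3\omega(B')$ is at most $C\omega(B')^p$. Therefore
\[
A(r)\le C_k\sE_U(f)+Ck^{-p}\sum_{j=1}^kA(8^jr).
\]
Choose $k$ with $Ck^{1-p}\le1/2$. Induction over decreasing $r$ gives $A(r)\le2C_k\sE_U(f)$.
\end{proof}

For each dyadic $r$, fix a partition of unity $\{\psi_B:B\in\sB_r\}$ on $U$ such that $\psi_B$ is $(C/r)$-Lipschitz on $U$ and vanishes outside $\frac14B$. This is possible because the balls $\frac18B$ cover $U$.

\begin{lemma}\label{l:approx}
Let $f\in W^{1,p}(U)$, and set $f_r=\sum_{B\in\sB_r}f_B^-\psi_B$. Then $f_r\in W^{1,p}(U)\cap M^{1,p}(U)$ and $\sE_U(f_r)\lesssim\sE_U(f)$. Moreover, $f_r\to f$ a.e.\ on $U$ as $r\to0$.
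\end{lemma}

\begin{proof}
The convergence follows from Lemma \ref{l:sharp}(b), and \eqref{e:cheb} gives $\|f_r\|_p\lesssim\|f\|_p$. Let $G=\sum_{B\in\sB_r}\gamma(B)\one_B$. By Lemma \ref{l:single}, $\|G\|_p^p\lesssim\sE_U(f)$.

Let $x,y\in U$ with $d(x,y)<r/8$. If $\psi_B(x)\ne0$ or $\psi_B(y)\ne0$, then $x\in\frac12B$. By Lemma \ref{l:sharp}(a), any two such balls satisfy $|f_B^--f_{B'}^-|\le\omega(B)+\omega(B')$. Since $\sum_B(\psi_B(x)-\psi_B(y))=0$, it follows that
\[
|f_r(x)-f_r(y)|\lesssim d(x,y)G(x).
\]
Thus the locally Lipschitz function $f_r$ satisfies $g_{f_r}\lesssim G$, and $CG+8|f_r|/r$ is a Haj\l asz gradient of $f_r$.
\end{proof}

\subsection{Summing over all scales}\label{ss:sum}

Lemma \ref{l:approx} does not bound the $M^{1,p}$ norm of $f_r$ uniformly in $r$. The next proposition does. Only the case $\epsilon=0$ is needed for Theorem \ref{t:main}, and in that case the weight $w$ in the proof can be taken to be $1$.

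\begin{proposition}\label{p:main}
There is $\epsilon_0\in(0,1]$ such that for all $\epsilon\in[0,\epsilon_0]$ and all $f\in W^{1,p}(U)\cap M^{1,p}(U)$,
\[
\int_X(f^\#)^{p+\epsilon}\,dm\lesssim N:=\int_U\bigl(g_f^{p+\epsilon}+|f|^{p+\epsilon}\bigr)\,dm .
\]
\end{proposition}

\begin{proof}
We shall choose two large integers, first $k$ and then $\ell$. Let $T=T_k$ and $\eta=\eta_k$ be as in Proposition \ref{p:bad}, and let $\epsilon_0=1/k$. For $L\ge1$, put
\[
w(\lambda)=(\lambda\wedge L)^\epsilon,\qquad\Theta(\lambda)=\lambda^pw(\lambda),\qquad\Lambda=\int_X\Theta(f^\#)\,dm .
\]
The function $w$ is non-decreasing, and $w(A\lambda)\le A^\epsilon w(\lambda)$ for $A\ge1$. By Lemma \ref{l:sharp}(d), $\Lambda<\infty$. It suffices to show that $\Lambda\lesssim N$ uniformly in $L$. The Haj\l asz gradient $h=16f^\#+4|f|$ satisfies
\begin{equation}\label{e:h}
\int_U\Theta(h)\,dm\lesssim\Lambda+N .
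\end{equation}

For $\mu>0$, the function $f$ is $2\mu$-Lipschitz on $U\cap\{h\le\mu\}$ after removal of a null set. Let $f^{(\mu)}$ be a $2\mu$-Lipschitz function on $X$ that agrees with $f$ there. As in \cite{KZ}, we average these truncations. For $\lambda\in2^\Z$, set
\[
v_\lambda=\frac1\ell\sum_{i=\ell+1}^{2\ell}f^{(2^i\lambda)} .
\]
Then $v_\lambda=f$ a.e.\ on $U\cap\{h\le2^\ell\lambda\}$. Almost everywhere on $U$ we have
$g_{f^{(\mu)}}\le(g_f\wedge2\mu)+2\mu\one_{\{h>\mu\}}$. Summing a geometric series, we obtain for any $\delta>0$ that
\begin{equation}\label{e:gv}
g_{v_\lambda}\le\delta\lambda+G_\lambda+H_\lambda\quad\text{a.e.\ on }U,
\end{equation}
where
\[
G_\lambda=(g_f\wedge2^{2\ell+1}\lambda)\one_{\{g_f>\delta\lambda\}},\qquad
H_\lambda=\frac4\ell\,(h\wedge2^{2\ell}\lambda)\one_{\{h>2^\ell\lambda\}} .
\]
Fix $\delta=\delta_k\in(0,1)$ so that $(2\delta)^pm(TB)\le\eta m(B)/2$ for all balls $B$.

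At a point where $0<h<\infty$, there are $\ell$ values of $\lambda\in2^\Z$ with $2^\ell\lambda<h\le2^{2\ell}\lambda$. For smaller $\lambda$ the numbers $H_\lambda$ decay geometrically, and for larger $\lambda$ they vanish. A similar count applies to $G_\lambda$. Hence, a.e.\ on $U$,
\begin{equation}\label{e:GH}
\sum_\lambda w(\lambda)H_\lambda^p\lesssim\ell^{1-p}\Theta(h),\qquad
\sum_\lambda w(\lambda)G_\lambda^p\le C_{k,\ell}\,g_f^{p+\epsilon}.
\end{equation}

Let $\sS_\lambda=\{B\in\sB:\lambda<\gamma(B)\le2\lambda\}$. By the definition of $f^\#$,
\begin{equation}\label{e:levels}
\Lambda\lesssim\sum_{\lambda\in2^\Z}\Theta(\lambda)\,m\Bigl(\bigcup_{B\in\sS_\lambda}2B\Bigr).
\end{equation}
We assign each $B\in\sS_\lambda$ to the first of the following four cases that applies. Let $\Lambda_i$ denote the sum in \eqref{e:levels} when only the balls in Case $i$ are kept.

\smallskip
\noindent\textbf{Case 1}: $r(B)>1/T$. By \eqref{e:cheb} and bounded overlap,
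\[
\Lambda_1\lesssim\sum_{B\in\sB,\ r(B)>1/T}\gamma(B)^{p+\epsilon}m(B)\le C_kN .
\]

\noindent\textbf{Case 2}: $m(TB\cap U\cap\{h>2^\ell\lambda\})>\eta m(B)$. By the weak type $(1,1)$ maximal inequality, the union of the corresponding balls $TB$ has measure at most $C_km(U\cap\{h>2^\ell\lambda\})$. Therefore
\[
\Lambda_2\le C_k2^{-\ell p}\int_U\Theta(h)\,dm .
\]

\noindent\textbf{Case 3}: $\int_{TB\cap U}g_{v_\lambda}^p\,dm>\eta\lambda^pm(B)$. By \eqref{e:gv} and the choice of $\delta$,
\[
\lambda^pm(TB)\le C_k\int_{TB\cap U}(G_\lambda^p+H_\lambda^p)\,dm .
\]
The weak type $(1,1)$ inequality and \eqref{e:GH} give
\[
\Lambda_3\le C_k\sum_\lambda w(\lambda)\int_U(G_\lambda^p+H_\lambda^p)\,dm
\le C_{k,\ell}N+C_k\ell^{1-p}\int_U\Theta(h)\,dm .
\]

\noindent\textbf{Case 4}: All other balls. Fix $\lambda$ and a dyadic $r\le1/T$. The balls of $\sS_\lambda\cap\sB_r$ in this case satisfy \eqref{e:bad} with $v=v_\lambda$ and $t=\lambda r$. Multiply \eqref{e:key} by $w(\lambda)(\lambda r)^p$ and sum over $\lambda$ and $r$. This gives
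\[
\Lambda_4\lesssim\frac1{k^p}\sum_{j=1}^k\ \sum_{r\le1/T}\ \sum_{B'\in\sP_{8^jr}}\frac{m(B')}{r(B')^p}
\sum_{\lambda:\,\lambda r\le3\omega(B')}w(\lambda)(\lambda r)^p .
\]
In the innermost sum we have $\lambda\le3\cdot8^k\gamma(B')$. Since $\epsilon\le1/k$, this implies $w(\lambda)\le24\,w(\gamma(B'))$. That sum is therefore at most $Cw(\gamma(B'))\omega(B')^p$. For each $j$, a given ball $B'$ occurs for at most one $r$. By Lemma \ref{l:sharp}(e),
\[
\Lambda_4\lesssim k^{1-p}\sum_{B'\in\sP}\Theta(\gamma(B'))\,m(B')\lesssim k^{1-p}\Lambda ,
\]
with constants independent of $k$ and $\ell$.

\smallskip
Combining the four cases with \eqref{e:h} and \eqref{e:levels}, we obtain
\[
\Lambda\le\bigl(Ck^{1-p}+C_k\ell^{1-p}\bigr)\Lambda+C_{k,\ell}N .
\]
Since $p>1$, we can choose $k$ and then $\ell$ so that the coefficient of $\Lambda$ is at most $1/2$. As $\Lambda<\infty$, we conclude that $\Lambda\lesssim N$. Now let $L\to\infty$.
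\end{proof}

\subsection{Characterization and self-improvement}

\begin{proof}[Proof of Theorem \ref{t:main}]
(a)$\Rightarrow$(b). Let $f\in W^{1,p}(U)$ be admissible for $(E,F)$, and let $u$ be an extension with $\sE_X(u)\le K\sE_U(f)$. Choose continuous $u_i\to u$ in $W^{1,p}(X)$. Let $\chi$ be a Lipschitz function with compact support in $U$ that equals $1$ on $E\cup F$. The functions $\chi f+(1-\chi)u_i$ are admissible in $X$ and converge to $u$ in $W^{1,p}(X)$. Hence $\CAP_X(E,F)\le K\sE_U(f)$.

(b)$\Rightarrow$(c). This follows from Lemma \ref{l:md}, since $\hcap_X\le\CAP_X$. The assumption $\diam(U)>2$ was used there only for \eqref{MD}, which is unaffected by rescaling.

(a)$\Rightarrow$(d). We have just seen that (a) implies \eqref{MD}. The inequality follows by applying \eqref{e:ks} to an extension of $f$.

(d)$\Rightarrow$(c). Apply (d) to admissible functions.

(c)$\Rightarrow$(a). After rescaling, we may assume that $\diam(U)>2$. Let $f\in W^{1,p}(U)$, and let $f_r$ be as in Lemma \ref{l:approx}. By Lemma \ref{l:sharp}(c) and Proposition \ref{p:main} with $\epsilon=0$, each $f_r$ has a Haj\l asz gradient $h_r$ with
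\[
\|h_r\|_p^p\lesssim\sE_U(f_r)\lesssim\sE_U(f).
\]
By reflexivity of $L^p$ and Mazur's lemma, convex combinations of the $h_r$, with indices $r$ tending to $0$, converge in $L^p(U)$ and a.e.\ to some $h$. The same combinations of the $f_r$ converge a.e.\ to $f$. So $h$ is a Haj\l asz gradient of $f$, and $\|h\|_p^p\lesssim\sE_U(f)$. Thus $W^{1,p}(U)$ embeds continuously in $M^{1,p}(U)$, and Theorem \ref{t:hkt} provides a bounded linear extension operator.

When $\diam(U)>2$, no rescaling is needed and all constants above have the stated dependence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:open}]
We may assume that $\diam(U)>2$. By the preceding proof, condition (c) holds and $W^{1,p}(U)\subset M^{1,p}(U)$. Let $\epsilon_0$ be as in Proposition \ref{p:main}, and let $p\le p_1\le p+\epsilon_0$.

Suppose that $f\in W^{1,p_1}(U)$ has bounded support. Then $f\in W^{1,p}(U)$, and $g_f$ is bounded a.e.\ by the minimal $p_1$-weak upper gradient of $f$. Proposition \ref{p:main} and Lemma \ref{l:sharp}(c) give $\|f\|_{M^{1,p_1}(U)}\lesssim\|f\|_{W^{1,p_1}(U)}$. Functions of bounded support are dense in $W^{1,p_1}(U)$, and $M^{1,p_1}(U)$ is complete. So this bound holds on all of $W^{1,p_1}(U)$, and Theorem \ref{t:hkt} applies.
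\end{proof}

\subsection{Homogeneous Sobolev spaces}

\begin{proof}[Proof of Theorem \ref{t:hom}]
The implication (a)$\Rightarrow$(b) is proved as in Theorem \ref{t:main}, taking the $u_i$ to be mollifications of $u$.

Assume (b). This condition is invariant under dilations and implies the hypothesis of Lemma \ref{l:md}. Apply that lemma and Theorem \ref{t:main} to $R^{-1}U$, where $0<R<\diam(U)/2$. We find that $|B_U(x,R)|\gtrsim R^n$ for $x\in U$, and that every $f\in W^{1,p}(U)$ has an extension $u$ with
\begin{equation}\label{e:R}
\int_{\R^n}|\nabla u|^p\lesssim\int_U\bigl(|\nabla f|^p+R^{-p}|f|^p\bigr).
\end{equation}
The constants do not depend on $R$.

By the Poincar\'e inequality on balls of $\R^n$ and weak compactness, the set of functions on $U$ that have an extension with $\|\nabla u\|_p\le A$ is closed in $L^p_{\rm loc}(U)$, for each $A$. Using smooth approximation in $U$ and truncation, it therefore suffices to extend bounded continuous $f\in L^{1,p}(U)$.

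\smallskip
\noindent\textbf{Case 1}: $U$ is bounded. Take $R=\diam(U)/3$, and subtract a constant so that $0$ is a median of $f$. We use Maz'ya's truncation method \cite{Maz}. Let $j\in\Z$. Let $E\subset\{f\le0\}$ be compact with $|E|\ge|U|/3\gtrsim R^n$, and let $F\subset\{f\ge2^{j+1}\}$ be compact. The Poincar\'e inequality on a ball of radius $4R$ containing $U$, together with (b), gives
\[
|F|\lesssim R^p\hcap_{\R^n}(E,F)\lesssim R^p2^{-jp}\int_{\{2^j<f<2^{j+1}\}}|\nabla f|^p .
\]
Take the supremum over $F$, multiply by $2^{jp}$, and sum over $j$. Doing the same for $-f$, we get $\int_U|f|^p\lesssim R^p\int_U|\nabla f|^p$. Now \eqref{e:R} gives the required extension.

\smallskip
\noindent\textbf{Case 2}: $U$ is unbounded. Letting $R\to\infty$ in \eqref{e:R} gives the conclusion for all functions in $W^{1,p}(U)$. For every $u\in L^{1,p}(\R^n)$, there are $w_i\in C_c^\infty(\R^n)$ and constants $a_i$ such that $\nabla w_i\to\nabla u$ in $L^p$ and $w_i+a_i\to u$ in $L^p_{\rm loc}$ \cite{HaKa}. So the conclusion also holds for the restriction to $U$ of any $u\in L^{1,p}(\R^n)$.

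We may assume that $0\le f\le1$. Fix an integer $M\ge1$. For $0\le j<M$, exhaust the sets $\{f\le j/M\}$ and $\{f\ge(j+1)/M\}$ by compact sets, apply (b), and pass to a weak limit. This gives $u_j\in L^{1,p}(\R^n)$ with $0\le u_j\le1$, equal to $0$ a.e.\ on the first set and to $1$ a.e.\ on the second, such that
\[
\int_{\R^n}|\nabla u_j|^p\le KM^p\int_{\{j/M<f<(j+1)/M\}}|\nabla f|^p .
\]
Let $u=M^{-1}\sum_ju_j\in L^{1,p}(\R^n)$. At a.e.\ point of $U$, at most one $\nabla u_j$ is non-zero, and $|u-f|\le1/M$. Hence $\int_U|\nabla u|^p\le K\int_U|\nabla f|^p$. By the previous paragraph, $u|_U$ has an extension whose gradient has $L^p$ norm at most $C\|\nabla f\|_{L^p(U)}$, with $C$ independent of $M$. Let $M\to\infty$.
\end{proof}

\section{The heat kernel of reflected Brownian motion}\label{s:heat}

\subsection{Comparison of quadratic forms}

The Neumann semigroup $P_t^U$ of a Euclidean domain is conservative, so $D_t^U(f)=\langle f-P_t^Uf,f\rangle$. Since $1-e^{-a}\asymp a/(1+a)$ for $a\ge0$, the spectral theorem gives
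\begin{equation}\label{e:K}
D_t^U(f)\asymp\inf_{u\in W^{1,2}(U)}\Bigl(\int_U|f-u|^2+t\int_U|\nabla u|^2\Bigr),
\end{equation}
with absolute constants.

\begin{proof}[Proof of Theorem \ref{t:heat}]
Suppose that $U$ is an extension domain. Let $u\in W^{1,2}(U)$, and let $\tilde u$ be an extension with $\sE_{\R^n}(\tilde u)\lesssim\sE_U(u)$. Then $D_t(u)\le t\|\nabla\tilde u\|_2^2$ and $D_t(f-u)\le2\|f-u\|_2^2$. For $t\le1$ it follows that
\[
D_t(f)\lesssim\|f-u\|_2^2+t\sE_U(u)\lesssim\|f-u\|_2^2+t\|\nabla u\|_2^2+t\|f\|_2^2 .
\]
By \eqref{e:K}, this proves the first inequality in \eqref{e:heat}.

For the second, choose a dyadic $r$ with $r\le\sqrt t<2r$. Let $u=\sum_{B\in\sB_r}\psi_B\fint_{B_U}f$, where $\{\psi_B\}$ is a partition of unity as in \S\ref{ss:single}. By Theorem \ref{t:main}, \eqref{MD} holds. Jensen's inequality and bounded overlap give, as in the proof of Lemma \ref{l:hole},
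\[
\int_U|f-u|^2+t\int_U|\nabla u|^2\lesssim\iint_{U\times U}(f(x)-f(y))^2\,dJ_{4r}\lesssim D_t(f).
\]
Now use \eqref{e:K} again.

Conversely, assume \eqref{e:heat}. For $f\in W^{1,2}(U)$ and $r\le1$, taking $u=f$ in \eqref{e:K} gives
\[
\iint_{U\times U}(f(x)-f(y))^2\,dJ_r\lesssim D_{r^2}(f)\lesssim D^U_{r^2}(f)+r^2\|f\|_2^2\lesssim r^2\sE_U(f).
\]
It remains to verify \eqref{MD}. Fix $x\in U$, and let $f_\rho$ be the indicator of $B(x,\rho)\subset U$, normalized in $L^2$. The kernel $p_t^U$ is locally bounded on $U\times U$, by interior parabolic regularity. Hence, as $\rho\to0$,
\[
D_t^U(f_\rho)\to1,\qquad D_t(f_\rho)\to\int_Up_t(x,y)\,dy .
\]
By \eqref{e:heat}, $\int_Up_t(x,y)\,dy\ge1/(2C)$ whenever $t\le1/(2C)$. Choose $A$ so that $p_t(x,\cdot)$ has mass at most $1/(4C)$ outside $B(x,A\sqrt t)$. Then $|B_U(x,A\sqrt t)|\gtrsim t^{n/2}$ for these $t$, which implies \eqref{MD}. Thus condition (d) of Theorem \ref{t:main} holds.
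\end{proof}

\subsection{Concluding remarks}

The restriction $p>1$ cannot be removed. Let $U$ be a disk in the plane with a radius deleted. A function in $W^{1,1}(U)$, extended by zero, has bounded variation on $\R^2$ with a controlled norm. So condition (d) of Theorem \ref{t:main} holds with $p=1$. But $U$ is not a $W^{1,1}$-extension domain.

The comparison of quadratic forms in Theorem \ref{t:heat} cannot be replaced by pointwise two-sided Gaussian bounds. Such bounds imply a Poincar\'e inequality on balls, which fails for the double cone described in the introduction. For $n\ge3$, that domain is a $W^{1,2}$-extension domain.

Our results cover Dirichlet spaces with Gaussian space-time scaling, but not the general sub-Gaussian setting of \cite{Mur}. The proof of Proposition \ref{p:main} uses Lipschitz truncation and compares energy with the measure $m$. Neither is available when the energy measures are singular with respect to $m$. Conditions (a) and (b) of Theorem \ref{t:main} still make sense in that setting, and we do not know whether they remain equivalent.

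\end{document}
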